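\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\f}{{\mathrm f}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Gaussian estimates for noisy quantum motion]{Two-sided Gaussian estimates for a quantum particle in a noisy inhomogeneous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a quantum particle on $\Z^d$ subject to on-site Markovian or white noise, we prove two-sided Gaussian bounds and H\"older continuity for the mean transition probability. The background potential may be any bounded measurable function of space and time. In particular, the motion is diffusive for every bounded potential and every nonzero strength of the noise.
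\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

We study the spreading of a wave packet on $\Z^d$ in an arbitrary potential to which a noise, independent from site to site, has been added.

For the heat equation, inhomogeneity of the medium does not change the order of magnitude of transport. By the work of Nash \cite{Nash}, Moser \cite{Moser} and Aronson \cite{Aro}, the fundamental solution of a uniformly parabolic equation in divergence form is H\"older continuous and lies between two Gaussians. See also \cite{FS}, and \cite{Del} for graphs.

The model case for the quantum problem is
\begin{equation}\label{model}
i\partial_t\psi_t(x)=\sum_{y\sim x}\psi_t(y)+u(x)\psi_t(x)+\lambda\,\omega_x(t)\psi_t(x),
\end{equation}
where $u$ is bounded and the $\omega_x(t)\in\{-1,1\}$ flip independently at Poisson times. When $\lambda=0$, the motion may be ballistic, localized or anomalous, depending on $u$. When $\lambda\ne0$, it is expected to be diffusive whatever $u$ is.

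For white noise and $u=0$ the problem is exactly solvable \cite{HS,OE}. Markovian noise was studied by Pillet \cite{Pil}, and Tcheremchantsev \cite{Tch} obtained diffusive bounds up to logarithms. Diffusion of the mean square amplitude was proved by Kang and Schenker \cite{KS} for $u=0$, by Schenker \cite{Sch} for a class of random potentials after averaging over the potential, and by Schenker, Tilocco and Zhang \cite{STZ} for periodic $u$. Fr\"ohlich and Schenker \cite{FrS} treated Lindblad equations with a random potential, also on average. These proofs of diffusion use a Fourier transform, and so need translation invariance or periodicity of the averaged problem. It is conjectured in \cite{STZ} that \eqref{model} has positive and finite lower and upper diffusion constants for every bounded $u$.

We prove this, and obtain it from the analogue of the estimates of Nash and Aronson. For the solution of \eqref{model} with $\psi_0=\delta_0$, and $t\ge C(1+|x|)$,
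\[
c\,t^{-d/2}e^{-C|x|^2/t}\le \E|\psi_t(x)|^2\le C\,t^{-d/2}e^{-c|x|^2/t}.
\]
The expectation is over the noise only. The potential and the hopping amplitudes may depend on time, and the amplitudes may be complex. To our knowledge, the pointwise lower bound is new even for the Anderson and almost Mathieu potentials.

The function $\E|\psi_t(x)|^2$ does not solve a closed Markovian equation. We work instead with the equation for the density matrix, in which all transport comes from the skew-symmetric part of the generator. The upper bound combines a modified energy, as in the theory of hypocoercivity \cite{DMS,BDMMS}, with the methods of Nash and Davies \cite{Dav}. The lower bound is the main difficulty. It uses Moser's logarithmic estimate, with the logarithm taken in the sense of operators. As for the scalar forms of Lierl and Saloff-Coste \cite{LSC}, the skew-symmetric part can be handled because it obeys a Leibniz rule.

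Our hypotheses are Assumption \ref{asH}, on the Hamiltonian, and Assumption \ref{asN}, on the noise. The main results are Theorems \ref{upper}, \ref{lower} and \ref{holder}. Consequences for transport are given in Section \ref{sec:transport}. The two longer proofs are deferred to Section \ref{sec:proofs}.

\section{Framework}

We write $|x-y|$ for the graph distance, $x\sim y$ if $|x-y|=1$, and $B(x,R)$ for the closed ball. Its cardinality is $V_R$. A function of $x$ is identified with a diagonal matrix, so that $\one_x$ is the projection onto $\delta_x$.

\subsection{The Hamiltonian}
For $t\in\R$ let
\[
(H_t\psi)(x)=\sum_{y\sim x}h_t(x,y)\psi(y)+u_t(x)\psi(x),\qquad h_t(y,x)=\overline{h_t(x,y)},
\]
where $t\mapsto u_t(x)$ is real, measurable and locally bounded. We set $h_t(x,y)=0$ if $x,y$ are not neighbors.

\begin{assumption}\label{asH}
There is $\Lambda\ge1$ such that, for all $x\sim y$ and all $s,t$,
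\[
\Lambda^{-1}\le|h_t(x,y)|\le\Lambda,\quad |h_t(x,y)-h_s(x,y)|\le\Lambda|t-s|,\quad |u_t(x)-u_t(y)|\le\Lambda .
\]
\end{assumption}

\subsection{The noise}

\begin{assumption}\label{asN}
The dynamics is one of the following.
\begin{enumerate}
\item[(M)] Let $\omega_x(t)$, $x\in\Z^d$, be independent stationary copies of an irreducible continuous-time Markov chain on a finite set $S$, with invariant law $\pi$. Let $v:S\to\R$ be nonconstant. The wave function solves
\[ i\partial_t\psi_t(x)=(H_t\psi_t)(x)+v(\omega_x(t))\psi_t(x). \]
We set $p(t,y,s,x)=\E|\psi_t(y)|^2$, where $\psi_s=\delta_x$.
\item[(W)] Let $\gamma>0$. The density matrix solves the Lindblad equation
\[ \partial_t\rho_t=-i[H_t,\rho_t]-\gamma(\rho_t-\diag\rho_t). \]
We set $p(t,y,s,x)=\rho_t(y,y)$, where $\rho_s=\one_x$.
\end{enumerate}
\end{assumption}

Case (W) describes the average over a potential that is white noise in time. In case (M) we subtract a constant from $v$ so that $\pi(v)=0$, and we put $\kappa=\pi(v^2)>0$. Unless stated otherwise, constants $c,C\in(0,\infty)$ depend only on $d$, $\Lambda$ and the noise.

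\subsection{Reduction to finite dimensions}
Conjugation by the diagonal unitary $\exp(i\int_0^tu_s\,ds)$ leaves $p$ and the noise unchanged. It removes the potential and multiplies $h_t(x,y)$ by $\exp(i\int_0^t(u_s(x)-u_s(y))ds)$. For unbounded $u$, this is how the evolution is defined. After replacing $\Lambda$ by $\Lambda+\Lambda^2$, we may therefore assume that $u=0$.

Next, restrict $h$ to a centered cube of side $\ell$, and join opposite faces by edges of amplitude $1$. This gives a model on the torus $X=(\Z/\ell\Z)^d$. For fixed arguments its kernel converges to $p$ as $\ell\to\infty$, because the Dyson series converges uniformly in $\ell$ and each term is eventually independent of $\ell$. From now on we work on $X$, with constants independent of $\ell$. We tacitly take $\ell$ large compared with all times and distances that occur.

Let $\Omega=S^X$ with the product measure in case (M), and let $\Omega$ be a point in case (W). Let $\mathcal A$ be the algebra of functions from $\Omega$ to the complex $X\times X$ matrices, and set
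\[
\tau(A)=\E\tr A,\qquad \langle A,A'\rangle=\tau(A^*A'),\qquad \|A\|^2=\langle A,A\rangle .
\]
Order and functional calculus are understood pointwise on $\Omega$. The Euclidean norm of a vector is written $|\cdot|$. A \emph{solution} is a self-adjoint $\mathcal A$-valued solution of the master equation
\begin{equation}\label{master}
\partial_t\rho=L_t\rho:=-i[H_t+\mathsf V,\rho]+\N\rho .
\end{equation}
In case (W), $\mathsf V=0$ and $\N A=-\gamma(A-\diag A)$. In case (M), $\mathsf V$ is multiplication by $v_x=v(\omega_x)$, and $\N$ is the generator of the time-reversed product chain, acting entrywise. By the forward Kolmogorov equation, the conditional expectation of $\psi_t\psi_t^*$ given $\omega(t)$ solves \eqref{master}; this is Pillet's formula \cite{Pil}. In both cases $p(t,y,s,x)=\langle\one_y,\rho_t\rangle$, where $\rho_s=\one_x$.

In both cases, too,
\begin{equation}\label{jump}
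\N A=\sum_kc_k(T_kA-A),
\end{equation}
with scalar functions $c_k\ge0$ on $\Omega$ and unital $*$-homomorphisms $T_k$ of $\mathcal A$. In case (M), $T_k$ sets one coordinate of $\omega$ to a given value. In case (W), $k\in X$, $c_k=\gamma/4$, and $T_k$ is conjugation by $1-2\one_k$. We have $\E(\N A)(x,x)=0$, so the evolution preserves $\tau$. By \eqref{jump} and Duhamel's formula it preserves positivity. Consequently $\tau|\rho_t|$ is non-increasing for every solution.

Define the \emph{fluctuating part} of $A$ by $A^\f=A-\E A$ in case (M) and $A^\f=A-\diag A$ in case (W). For every entry,
\begin{equation}\label{gap}
\begin{split}
-2\operatorname{Re}\E\big[\overline{A(x,y)}\,(\N A)(x,y)\big]&=\sum_k\E\big[c_k|(T_kA-A)(x,y)|^2\big]\\
&\ge2\gamma\,\E|A^\f(x,y)|^2 .
\end{split}
\end{equation}
In case (W) this is a direct computation. In case (M) it is the tensorized Poincar\'e inequality, with $\gamma$ the spectral gap of the symmetrized one-site chain.

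The adjoint $L_t^*$ has the same form as $L_t$, with $-H_t$, $-v$ and the reversed chain. We choose all constants so that they serve for both. If $\rho_s=\one_x$, and $\hat\rho$ solves $-\partial_r\hat\rho_r=L_r^*\hat\rho_r$ with $\hat\rho_t=\one_y$, then
\begin{equation}\label{dual}
p(t,y,s,x)=\langle\hat\rho_r,\rho_r\rangle,\qquad s\le r\le t .
\end{equation}

\subsection{Some preliminary computations}
For self-adjoint $\rho\in\mathcal A$ set
\[
n=\diag\E\rho,\qquad a=\E\rho-n,\qquad \rho^\perp=\rho-n .
\]
We call $n$ the \emph{density} of $\rho$. The map $\rho\mapsto n$ is an orthogonal projection. In case (M) we have the orthogonal sum $\rho^\perp=a+\rho^\f$, as in \cite{KS}. In case (W), $\rho^\perp=a=\rho^\f$. We write
\[ |\nabla n|^2(x)=\sum_{y\sim x}|n(y)-n(x)|^2,\qquad \|\nabla n\|^2=\sum_x|\nabla n|^2(x), \]
and note that
\begin{equation}\label{comm}
[H_t,n](x,y)=h_t(x,y)\,(n(y)-n(x)).
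\end{equation}

\begin{lemma}\label{moments}
Let $\rho$ be self-adjoint, with $\partial_t\rho=L_t\rho+g$. Then
\begin{equation}\label{eqa}
\partial_t(n+a)=-i[H_t,n+a]+r_1+\E g,
\end{equation}
where $r_1$ has zero diagonal and $|r_1(x,y)|\le C\,\E|\rho^\f(x,y)|$. In case (M), put $b(x,y)=\E[v_x\rho(x,y)]$ for $x\ne y$. Then
\begin{equation}\label{eqb}
\partial_tb(x,y)=-i\kappa\,a(x,y)+r_2(x,y)+\E[v_xg(x,y)],
\end{equation}
where
\[
|b(x,y)|+|r_2(x,y)|\le C\sum_{|x'-x|+|y'-y|\le1}\E|\rho^\f(x',y')| .
\]
\end{lemma}

\begin{proof}
Taking expectations gives \eqref{eqa}, with $r_1=-\gamma\rho^\f$ in case (W) and $r_1(x,y)=-i\E[(v_x-v_y)\rho^\f(x,y)]$ in case (M). For \eqref{eqb}, multiply the equation by $v_x$ first. The functions $v_x$ and $\N^*v_x$ are bounded and have mean zero, and $\E[v_x(v_x-v_y)]=\kappa$. Hence $b(x,y)=\E[v_x\rho^\f(x,y)]$, and \eqref{eqb} holds with
\[
r_2(x,y)=\E\Big[-iv_x[H_t,\rho^\f](x,y)+\big(\N^*v_x-iv_x(v_x-v_y)\big)\rho^\f(x,y)\Big].\qedhere
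\]
\end{proof}

\section{Solutions of the master equation}

\subsection{Energy estimates}
For $\phi:X\to\R$ write $\rho^\phi=e^\phi\rho e^\phi$. Its density is $n^\phi=e^{2\phi}n$.

\begin{lemma}\label{energy}
Let $\rho$ be a solution, and let $\phi$ be $\alpha$-Lipschitz with $0\le\alpha\le1$. There is an absolutely continuous function $F$ such that $\frac12\|\rho_t^\phi\|^2\le F(t)\le2\|\rho_t^\phi\|^2$ and
\[
F'+c\big(\|(\rho^\phi)^\perp\|^2+\|\nabla n^\phi\|^2\big)\le C\alpha^2F .
\]
\end{lemma}

The proof is in Section \ref{ssec:energy}. For $s\le t$ the lemma gives
\begin{gather}
\|\rho_t^\phi\|^2\le4e^{C\alpha^2(t-s)}\|\rho_s^\phi\|^2,\label{davies}\\
\int_s^t\big(\|\rho_r^\perp\|^2+\|\nabla n_r\|^2\big)\,dr\le C\|\rho_s\|^2 .\label{diss}
\end{gather}
The Poincar\'e inequality on boxes of side comparable to $r\ge1$ yields
\[ \|n\|^2\le Cr^2\|\nabla n\|^2+Cr^{-d}\Big(\sum_x|n(x)|\Big)^2, \]
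and $\sum_x|n(x)|\le\tau|\rho|$. Thus the function $F$ associated with $\phi=0$ satisfies
\begin{equation}\label{nash}
F'\le-c_0r^{-2}F+Cr^{-d-2}(\tau|\rho|)^2\qquad\text{for } r\ge1 .
\end{equation}

\subsection{Estimates for non-negative solutions}

\begin{proposition}\label{decay}
Let $\rho\ge0$ be a solution with $\tau(\rho_0)\le1$ and $\|\rho_0\|\le1$. Suppose that $\rho_0=\one_A\rho_0\one_A$, where $A\subset X$ is nonempty, and let $d_A$ be the distance to $A$. Then
\[
\|\rho_t^{\alpha d_A}\|^2\le C(1+t)^{-d/2}e^{C\alpha^2t},\qquad t\ge0,\ 0\le\alpha\le1 .
\]
\end{proposition}

\begin{proof}
Apply \eqref{nash} with $r^2=1+\theta t$ and $\theta=c_0/d$. We get $((1+\theta t)^dF)'\le C(1+\theta t)^{d/2-1}$, which proves the case $\alpha=0$.

Let $U(t,\alpha)=(1+t)^{d/2}\|\rho_t^{\alpha d_A}\|^2$. By the Cauchy--Schwarz inequality, $U(t,\alpha)^2\le U(t,0)U(t,2\alpha)$. Together with \eqref{davies} this gives
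\[
U(t,\alpha)\le Ce^{C\alpha^2t}\,U(t/4,2\alpha)^{1/2},\qquad 0<\alpha\le1 .
\]
The substitution $(t,\alpha)\mapsto(t/4,2\alpha)$ preserves $\alpha^2t$. Iterate it until a pair $(t',\alpha')$ with $\frac12<\alpha'\le1$ is reached. Then $t'\le4\alpha^2t$, and \eqref{davies} gives $U(t',\alpha')\le4(1+t')^{d/2}e^{C\alpha^2t}\le Ce^{C\alpha^2t}$. The exponents $1,\frac12,\frac14,\dots$ have sum $2$, so the assertion follows.
\end{proof}

\begin{definition}
A \emph{state} is an element $\sigma\ge0$ of $\mathcal A$ with $\tau(\sigma)=1$ and $\|\sigma\|\le1$. It is \emph{concentrated} in $B\subset X$ if $\tau(\one_B\sigma)\ge7/8$.
\end{definition}

The next theorem is the main technical result. It is proved in Section \ref{ssec:spread}.

\begin{theorem}\textbf{\em (Spreading of positivity)}\label{spread}
There are constants $\delta,R_0,C>0$ with the following property. Let $R\ge R_0$, and let $\rho$ be a solution such that $\rho_0$ is a state concentrated in $B(x_0,R)$. Then, for all $t\in[R^2,3R^2]$ outside a set of measure at most $R^2/4$,
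\begin{equation}\label{good}
\#\{y\in B(x_0,2R):n_t(y)<\delta R^{-d}\}\le\tfrac14V_R,\qquad \|\rho_t^\perp\|\le CR^{-d/2-1}.
\end{equation}
\end{theorem}

To iterate the theorem we must discard the part of $\rho_t$ that lies outside a ball. The inequality $\rho\ge\one_B\rho\one_B$ is false in general. The following lemma replaces it.

\begin{lemma}\label{step}
After increasing $R_0$, there is a constant $m_*\in(0,1)$ such that the following holds in the setting of Theorem \ref{spread}. If $t\in[R^2,3R^2]$ satisfies \eqref{good} and $|x_1-x_0|\le R$, then $\rho_t\ge m_*\sigma$ for some state $\sigma$ concentrated in $B(x_1,R)$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_t$ and $B=B(x_1,R)$. By \eqref{good}, $m:=\tau(\one_B\rho)\ge\frac34\delta V_RR^{-d}\ge m_*$. Set
\[ \sigma=m^{-1}\rho^{1/2}\one_B\rho^{1/2}. \]
Then $\tau(\sigma)=1$ and $0\le m\sigma\le\rho$. By Proposition \ref{decay}, $\|\sigma\|\le\|\rho\|/m\le CR^{-d/2}\le1$ for large $R$. The spectral theorem and the inequality $(\sqrt\xi-\sqrt\eta)^2\le|\xi-\eta|$ give
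\begin{align*}
m\,\tau(\one_{X\setminus B}\sigma)&\le\sum_{x\in B}\E\big|(\rho^{1/2}-n(x)^{1/2})\delta_x\big|^2\\
&\le\sum_{x\in B}\E\big|(\rho-n(x))\delta_x\big|\le V_R^{1/2}\|\rho^\perp\|\le C/R .
\end{align*}
Here we used $(\rho-n(x))\delta_x=\rho^\perp\delta_x$. For large $R$ the right hand side is at most $m_*/8$.
\end{proof}

\section{Main results}

Assumptions \ref{asH} and \ref{asN} are in force. They are invariant under shifts of time, so we take $s=0$ in the proofs.

\subsection{Gaussian estimates}

\begin{theorem}\textbf{\em (Upper bound)}\label{upper}
For all $x,y\in\Z^d$ and $T=t-s>0$,
\[
p(t,y,s,x)\le\frac{C}{(1+T)^{d/2}}\exp\Big(-c\,\frac{|x-y|^2}{T\vee|x-y|}\Big).
\]
\end{theorem}

\begin{proof}
Put $r=|x-y|$, and use \eqref{dual} at time $T/2$. Since $d_{\{x\}}+d_{\{y\}}\ge r$, the Cauchy--Schwarz inequality and Proposition \ref{decay}, applied to $\rho$ and $\hat\rho$, give
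\[ p(T,y,0,x)\le C(1+T)^{-d/2}e^{-2\alpha r+C_1\alpha^2T},\qquad 0\le\alpha\le1, \]
with $C_1\ge1$. Take $\alpha=r/(C_1(T\vee r))$.
\end{proof}

\begin{theorem}\textbf{\em (Lower bound)}\label{lower}
For all $x,y\in\Z^d$ and $T=t-s\ge C(1+|x-y|)$,
\[
p(t,y,s,x)\ge\frac{c}{T^{d/2}}\exp\Big(-C\,\frac{|x-y|^2}{T}\Big).
\]
\end{theorem}

\begin{proof}
Let $r=|x-y|$, $q=\lceil24r^2/T\rceil$ and $R^2=T/(2q+4)$. The hypothesis on $T$ makes $R$ as large as we wish. If $r\ge1$ then $qR\ge(qT/6)^{1/2}\ge2r$. So there are points $x=x_0,\dots,x_q=y$ with $|x_{j+1}-x_j|\le R$.

Let $I_j=[2jR^2,(2j+1)R^2]$. For $t\in I_j$ we have $I_{j+1}-t\subset[R^2,3R^2]$. Start from $\rho_0=\one_x$ and $t_0=0$. By induction, Theorem \ref{spread}, Lemma \ref{step} and preservation of positivity give times $t_j\in I_j$ and states $\sigma_j$ concentrated in $B(x_j,R)$ such that $\rho_{t_j}\ge m_*^j\sigma_j$, for $0\le j\le q$.

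Let $\rho'$ be the solution equal to $\sigma_q$ at time $t_q$, and let $\hat\rho$ be the backward solution with $\hat\rho_T=\one_y$. Note that $T-I_{q+1}=[R^2,2R^2]$. By Theorem \ref{spread}, there is $t\in I_{q+1}$ at which both $\rho'$ and $\hat\rho$ satisfy \eqref{good} with center $y$. Both densities are then at least $\delta R^{-d}$ on a common half of $B(y,R)$. By \eqref{dual},
\[
p(T,y,0,x)\ge m_*^q\langle\hat\rho_t,\rho'_t\rangle\ge m_*^q\big(\tfrac12\delta^2V_RR^{-2d}-CR^{-d-2}\big)\ge c\,m_*^qR^{-d}.
\]
Since $R^2\le T$ and $q\le1+24r^2/T$, the theorem follows.
\end{proof}

\subsection{H\"older continuity}

\begin{theorem}\textbf{\em (H\"older continuity)}\label{holder}
There is a constant $\beta\in(0,1)$ such that, for $T=t-s\ge1$ and all $x,x',y,y'\in\Z^d$,
\[
|p(t,y,s,x)-p(t,y',s,x')|\le\frac{C}{T^{d/2}}\Big(\frac{|x-x'|+|y-y'|}{\sqrt T}\Big)^{\beta}.
\]
\end{theorem}

\begin{proof}
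We use the overlap argument of Nash \cite{Nash}, arranged as in the proof of Harris' theorem in \cite{HM}. By duality we may assume $y=y'$ and $x\ne x'$. Let $\sigma$ be the solution with $\sigma_0=\one_x-\one_{x'}$. Let $\phi=d_{\{x\}}$ and $r_k=2^kC_*|x-x'|$, where $C_*$ is a large constant fixed last. Put $t_k=r_k^2$ and
\[
m_k=\tau|\sigma_{t_k}|,\qquad E_k=r_k^{d/2}\|\sigma_{t_k}^{\phi/r_k}\| .
\]
The sequence $m_k$ is non-increasing, $m_0\le2$, and $E_0\le C$ by Proposition \ref{decay}.

\smallskip
STEP 1. By the Cauchy--Schwarz inequality and \eqref{davies}, $E_{k+1}^2\le Cr_k^{d/2}\|\sigma_{t_{k+1}}\|E_k$. By \eqref{nash} with $r=\theta r_k\ge1$,
\[ r_k^{d/2}\|\sigma_{t_{k+1}}\|\le Ce^{-c/\theta^2}E_k+C\theta^{-d/2}m_k . \]
Fixing $\theta$ small, we obtain $E_{k+1}\le\frac14E_k+C_2m_k$. Hence
\begin{equation}\label{lyap}
E_{k+l}\le\tfrac14E_k+2C_2m_k\qquad\text{for all } l\ge1 .
\end{equation}

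STEP 2. We show that there are constants $l\ge1$ and $\eta\in(0,1)$ such that $E_k\le8C_2m_k$ implies $m_{k+l}\le(1-\eta)m_k$. We may assume $m_k>0$. The positive and negative parts of $2\sigma_{t_k}/m_k$ have trace $1$ and norm at most $16C_2r_k^{-d/2}\le1$, so they are states. Since $|\sigma|(z,z)\le|\sigma\delta_z|$,
\[
\sum_{\phi(z)>Kr_k}\E|\sigma_{t_k}|(z,z)\le E_kr_k^{-d/2}\Big(\sum_{\phi(z)>Kr_k}e^{-2\phi(z)/r_k}\Big)^{1/2}\le\frac{m_k}{16}
\]
for a large constant $K$. Both states are therefore concentrated in $B(x,R)$, where $R=Kr_k$.

Let them evolve from time $t_k$. At some time in $t_k+[R^2,2R^2]$ the resulting states $\rho_+$ and $\rho_-$ both satisfy \eqref{good}. Their densities dominate $D=\delta R^{-d}\one_A$ for some $A\subset B(x,R)$ with $\#A\ge V_R/2$. We have $D-\rho_\pm\le D$ and $D-\rho_\pm\le-\rho_\pm^\perp$. The first inequality shows that the positive part of $D-\rho_\pm$ has rank at most $V_R$. The second then bounds its trace $\tau$ by $V_R^{1/2}\|\rho_\pm^\perp\|\le C/R$. Thus
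\[ \tau|\rho_\pm-D|\le1-\tau(D)+C/R\le1-\eta \]
if $C_*$ is large. It follows that $\tau|\rho_+-\rho_-|\le2(1-\eta)$. Choose $l$ with $4^l\ge1+2K^2$.

\smallskip
STEP 3. Let $\epsilon=\eta/(4C_2)$ and $w_k=m_k+\epsilon E_k$. If $E_k\le8C_2m_k$, then Step 2 and \eqref{lyap} give $w_{k+l}\le(1-\frac\eta2)m_k+\frac\epsilon4E_k$. Otherwise \eqref{lyap} gives
\[ w_{k+l}\le m_k+\tfrac\epsilon2E_k\le(1-\tfrac\eta2)m_k+\tfrac{3\epsilon}4E_k. \]
So $E_k\le C2^{-\beta k}$ for some $\beta\in(0,1)$. If $t_0>T/2$, the assertion follows from Theorem \ref{upper}. Otherwise choose $k$ with $T/8<t_k\le T/2$. By \eqref{dual} and Proposition \ref{decay},
\[
|p(T,y,0,x)-p(T,y,0,x')|\le\|\hat\rho_{t_k}\|\,\|\sigma_{t_k}\|\le CT^{-d/2}2^{-\beta k},
\]
and $2^{-k}\le C|x-x'|/\sqrt T$.
\end{proof}

\section{Estimates for transport}\label{sec:transport}

\begin{corollary}\textbf{\em (Diffusion for arbitrary potentials)}\label{diffusion}
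Let the initial wave function be a finitely supported unit vector $\psi_0$, and let $n_t$ be the mean position distribution at time $t$. For every $k>0$,
\[
0<\liminf_{t\to\infty}t^{-k/2}\sum_y|y|^kn_t(y)\le\limsup_{t\to\infty}t^{-k/2}\sum_y|y|^kn_t(y)<\infty .
\]
In particular, \eqref{model} has positive and finite lower and upper diffusion constants for every bounded $u$ and every $\lambda\ne0$.
\end{corollary}

\begin{proof}
Let $A$ be the support of $\psi_0$. Since $\psi_0\psi_0^*\le\one_A$, we have $n_t(y)\le\sum_{x\in A}p(t,y,0,x)$. Theorem \ref{upper} gives the upper bound. It also shows that a ball of radius $\epsilon\sqrt t$ carries at most half of the mass, if $\epsilon$ is small and $t$ is large.
\end{proof}

\begin{corollary}\textbf{\em (Mean occupation time)}
The integral $\int_0^\infty p(t,y,0,x)\,dt$ is infinite if $d\le2$. If $d\ge3$, it is bounded above and below by constant multiples of $(1+|x-y|)^{2-d}$.
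\end{corollary}

\begin{proof}
Integrate the bounds of Theorems \ref{upper} and \ref{lower}.
\end{proof}

\begin{corollary}\textbf{\em (Local limit theorem)}
Suppose that the law of $y/\sqrt t$ under $p(t,\cdot,0,0)$ converges weakly to a Gaussian law with density $\Phi$. Then
\[ \lim_{t\to\infty}\sup_y\big|t^{d/2}p(t,y,0,0)-\Phi(y/\sqrt t)\big|=0 . \]
\end{corollary}

\begin{proof}
By Theorems \ref{upper} and \ref{holder}, the functions $\xi\mapsto t^{d/2}p(t,\lfloor\xi\sqrt t\rfloor,0,0)$ are uniformly bounded, uniformly small at infinity, and asymptotically equicontinuous. Every uniform limit point equals $\Phi$.
\end{proof}

By the central limit theorem of \cite{STZ}, the hypothesis holds for \eqref{model} when $u$ is periodic.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma \ref{energy}}\label{ssec:energy}

Write $\sigma=\rho^\phi$. In this proof $n,a,b$ are the quantities associated with $\sigma$. Multiplication by $e^\phi$ commutes with $\mathsf V$ and $\N$, so $\partial_t\sigma=L_t\sigma+g$, where
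\[ g=-i(K\sigma-\sigma K^*),\qquad K=e^\phi H_te^{-\phi}-H_t . \]
The matrix $K$ has zero diagonal and operator norm at most $C\alpha$. In particular $\langle n,Kn-nK^*\rangle=0$. Therefore
\[ \|g\|\le C\alpha\|\sigma\|,\qquad |\langle\sigma,g\rangle|\le C\alpha\|\sigma\|\,\|\sigma^\perp\| . \]
Abbreviate $\mathsf f=\|\sigma^\f\|$, $\mathsf a=\|a\|$, $\mathsf d=\|\nabla n\|$ and $\mathsf s=\alpha\|\sigma\|$. The commutator term in \eqref{master} is skew-symmetric. So \eqref{gap} gives
\[
\frac d{dt}\|\sigma\|^2\le-2\gamma\mathsf f^2+C\mathsf s(\mathsf f+\mathsf a).
\]
By \eqref{comm} and \eqref{eqa},
\[
\|\partial_tn\|\le C(\mathsf a+\mathsf s),\qquad\|\partial_ta\|\le C(\mathsf d+\mathsf a+\mathsf f+\mathsf s).
\]

In case (M), let $M_1=\operatorname{Im}\sum_{x\ne y}\overline{a(x,y)}\,b(x,y)$. By \eqref{eqb},
\[ M_1'\le-\kappa\mathsf a^2+C\mathsf a(\mathsf f+\mathsf s)+C\mathsf f(\mathsf d+\mathsf a+\mathsf f+\mathsf s), \]
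and hence
\[
M_1'\le-c\,\mathsf a^2+C(\mathsf f^2+\mathsf s^2)+C\mathsf f\,\mathsf d .
\]
In case (W) we have $\mathsf a=\mathsf f$, and the last inequality holds with $M_1=0$.

In both cases, let
\[ M_2=\operatorname{Im}\sum_{x\sim y}\overline{h_t(x,y)}\,(n(y)-n(x))\,a(x,y), \]
the sum being over ordered pairs. By \eqref{comm}, \eqref{eqa} and Assumption \ref{asH},
\[
M_2'\le-\Lambda^{-2}\mathsf d^2+C\mathsf d(\mathsf a+\mathsf f+\mathsf s)+C\mathsf a(\mathsf a+\mathsf s)
\le-c\,\mathsf d^2+C(\mathsf a^2+\mathsf f^2+\mathsf s^2).
\]

Set $F=\|\sigma\|^2+\epsilon^2M_1+\epsilon^3M_2$. We have $|M_1|+|M_2|\le C\|\sigma\|^2$ and $C\epsilon^2\mathsf f\mathsf d\le\frac c2\epsilon^3\mathsf d^2+C'\epsilon\mathsf f^2$. For a small constant $\epsilon$ we therefore have $\frac12\|\sigma\|^2\le F\le2\|\sigma\|^2$ and
\[
F'\le-\gamma\mathsf f^2-\tfrac c2\epsilon^2\mathsf a^2-\tfrac c2\epsilon^3\mathsf d^2+C\mathsf s(\mathsf f+\mathsf a+\mathsf s).
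\]
Young's inequality and $\|\sigma^\perp\|\le\mathsf a+\mathsf f$ finish the proof. \qed

\subsection{Proof of Theorem \ref{spread}}\label{ssec:spread}

\subsubsection{Heuristics}
This paragraph only describes the plan. Let $\varepsilon=\delta R^{-d}$. We would like to apply Moser's argument to $\log(\varepsilon+n)$, but this function satisfies no usable differential inequality. The operator $\log(1+\rho/\varepsilon)$ does. We expand its entries around the diagonal matrix $n$. The linear terms are typically of order $R^{-1}$, and their coefficients are controlled uniformly in $\delta$. The remainders depend badly on $\delta$, but they are quadratic in $\rho^\perp$ and $\nabla n$. By \eqref{diss} they are of order $R^{-2}$ in $L^1$. An $L^1$ Poincar\'e inequality therefore lets us choose $\delta$ first and $R_0$ afterwards. A logarithmic transform is combined with a weak Poincar\'e inequality in \cite{GI} as well, for scalar kinetic equations.

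\subsubsection{The logarithm of a solution}
Let $\rho\ge0$ be a solution and $\varepsilon>0$. For $\mu>0$ let $G_\mu=(\rho+\mu)^{-1}$, and set
\begin{gather*}
W=\log(1+\rho/\varepsilon)=\int_\varepsilon^\infty(\mu^{-1}-G_\mu)\,d\mu,\\
\Gamma(x)=\int_\varepsilon^\infty\mu\,\E|G_\mu^\f\delta_x|^2\,d\mu,\qquad e(x)^2=\E|\rho^\perp\delta_x|^2 .
\end{gather*}
All these quantities depend on time. Constants below do not depend on $\varepsilon$.

\begin{lemma}\label{log}
We have $0\le\E W(x,x)\le\log(1+n(x)/\varepsilon)$ and
\begin{equation}\label{super}
\partial_t\E W(x,x)\ge-i\,\E[H_t,W](x,x)+2\gamma\Gamma(x).
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is Jensen's inequality. Write $G=G_\mu$, so that $\partial_tG=-G(L_t\rho)G$. The Leibniz rule for commutators gives $-G[H_t+\mathsf V,\rho]G=[H_t+\mathsf V,G]$. Let $D_k=T_kG-G$. Since $T_kG=(T_k\rho+\mu)^{-1}$, the resolvent identity gives
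\[
-G(T_k\rho-\rho)G=G(T_k\rho+\mu)D_k=D_k-D_k(T_k\rho+\mu)D_k\le D_k-\mu D_k^2 .
\]
By \eqref{jump}, $\partial_tG\le L_tG-\mu\sum_kc_kD_k^2$. Take the expectation of the $(x,x)$ entry, to which $\mathsf V$ and $\N$ do not contribute. Then apply \eqref{gap} and integrate in $\mu$.
\end{proof}

Let $G^0_\mu=(n+\mu)^{-1}$. Then $(G^0_\mu)^\f=0$ and $G_\mu-G_\mu^0=-G_\mu\rho^\perp G_\mu^0$. Thus $\E|G_\mu^\f\delta_x|^2\le\mu^{-4}e(x)^2$, and
\begin{equation}\label{crude}
\Gamma(x)\le e(x)^2/\varepsilon^2 .
\end{equation}
A second use of the resolvent identity gives
\begin{equation}\label{expand}
(n(x)+\mu)(n(y)+\mu)\,(G_\mu-G^0_\mu)(x,y)=-\rho^\perp(x,y)+(\rho^\perp G_\mu\rho^\perp)(x,y).
\end{equation}
The last term has norm at most $e(x)e(y)/\mu$ in $L^1(\Omega)$. Taking fluctuating parts, we obtain
\begin{equation}\label{fluct}
\E|\rho^\f(x,y)|\le(n(x)+\mu)(n(y)+\mu)\big(\E|G_\mu^\f\delta_y|^2\big)^{1/2}+2e(x)e(y)/\mu .
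\end{equation}
Taking expectations in \eqref{expand} and integrating in $\mu$, we obtain for $x\ne y$
\begin{equation}\label{offW}
\Big|\E W(x,y)-a(x,y)\int_\varepsilon^\infty\frac{d\mu}{(n(x)+\mu)(n(y)+\mu)}\Big|\le\frac{e(x)e(y)}{\varepsilon^2}.
\end{equation}

\subsubsection{Estimates on unit cells}
Fix a smooth $\chi\ge0$, supported in $[-1,1]$, whose translates $\chi_j=\chi(\cdot-j)$, $j\in\Z$, have sum $1$. For $z=(j,x)\in\Z\times X$ put $J=[j-1,j+1]$ and
\begin{gather*}
\mathsf e_z^2=\int_J\sum_{y\in B(x,3)}\big(e(y)^2+|\nabla n|^2(y)\big)dt,\qquad
\mathsf g_z^2=\int_J\sum_{y\in B(x,3)}\Gamma(y)\,dt,\\
\Theta_z=\mathsf g_z+\mathsf e_z^2/\varepsilon^2 .
\end{gather*}

\begin{lemma}\label{cell}
For $z=(j,x)$ and $y\sim x$,
\[
\int_J\Big|\log\frac{\varepsilon+n_t(y)}{\varepsilon+n_t(x)}\Big|\,dt+\Big|\int\chi_j(t)\,h_t(y,x)\,\E W_t(x,y)\,dt\Big|\le C\Theta_z .
\]
\end{lemma}

\begin{proof}
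STEP 1. By \eqref{eqa}, $|\partial_tn(x')|\le Ce(x')$. So the oscillation of $n$ on $J\times B(x,3)$ is at most $C_3\mathsf e_z$.

Suppose that $C_3\mathsf e_z>\varepsilon/2$. By \eqref{offW} and $|a(x,y)|\le e(x)$, the left hand side of the assertion is at most $C(\mathsf e_z/\varepsilon+\mathsf e_z^2/\varepsilon^2)\le C\mathsf e_z^2/\varepsilon^2$, and we are done.

From now on assume that $C_3\mathsf e_z\le\varepsilon/2$. With $m=\varepsilon+n_j(x)$, we have $m/2\le\varepsilon+n\le2m$ on $J\times B(x,3)$. Set
\[ Z_t=\sum_{x',y'\in B(x,3)}\E|\rho_t^\f(x',y')|,\qquad \overline Z=\int_JZ_t\,dt . \]
For each $t$ and $y'$, the definition of $\Gamma$ provides $\mu\in[m,2m]$ with $\E|G^\f_\mu\delta_{y'}|^2\le\Gamma(y')/m^2$. Using this $\mu$ in \eqref{fluct}, we get
\begin{equation}\label{Zbar}
\overline Z\le C(m\,\mathsf g_z+\mathsf e_z^2/\varepsilon)\le Cm\,\Theta_z .
\end{equation}

STEP 2. Let $\zeta$ be a Lipschitz function with $|\zeta|+|\zeta'|\le C$. For $t_1<t_2$ in $J$ and $x',y'\in B(x,2)$,
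\begin{equation}\label{weak}
\Big|\int_{t_1}^{t_2}\zeta(t)\,a_t(x',y')\,dt\Big|\le C\big(\overline Z+|\zeta(t_1)|Z_{t_1}+|\zeta(t_2)|Z_{t_2}\big).
\end{equation}
In case (W) this holds because $a=\rho^\f$. In case (M) it follows from \eqref{eqb}, with $g=0$, by an integration by parts.

The integral in \eqref{offW} differs from $1/m$ by at most $C\mathsf e_z/\varepsilon^2$. Hence
\[ \int_J|\E W(x,y)-a(x,y)/m|\,dt\le C\mathsf e_z^2/\varepsilon^2. \]
Now \eqref{weak} with $\zeta=\chi_jh(y,x)$, together with \eqref{Zbar}, bounds the second term of the assertion.

\smallskip
STEP 3. Let $\Delta_t=n_t(y)-n_t(x)$, and let $\overline\Delta$ be its mean over $J$. We have $\partial_tn(x')=-i[H_t,a](x',x')$, and the entries of $H_t$ are Lipschitz. So \eqref{weak} gives $|\Delta_{t_2}-\Delta_{t_1}|\le C(\overline Z+Z_{t_1}+Z_{t_2})$. Integrating in both variables,
\begin{equation}\label{osc}
\int_J|\Delta_t-\overline\Delta|\,dt\le C\overline Z .
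\end{equation}
Let $\zeta\ge0$ be a translate of a fixed smooth function of integral $1$, supported in $|t-j|\le\frac12\Lambda^{-2}$. By Assumption \ref{asH}, $|\int\zeta h_t(x,y)\,dt|\ge1/(2\Lambda)$. Test the $(x,y)$ entry of \eqref{eqa} against $\zeta$. By \eqref{comm},
\[
i\int\zeta\,h_t(x,y)\Delta_t\,dt=\int\big(\zeta'a-i\zeta[H_t,a]+\zeta r_1\big)(x,y)\,dt .
\]
By \eqref{weak}, the right hand side has modulus at most $C\overline Z$. With \eqref{osc} this gives $|\overline\Delta|\le C\overline Z$, and then $\int_J|\Delta_t|\,dt\le C\overline Z$. The first term of the assertion is at most $\frac2m\int_J|\Delta_t|\,dt$, so \eqref{Zbar} completes the proof.
\end{proof}

\subsubsection{End of the proof}
Let $\rho$ be as in Theorem \ref{spread}. Let $\delta\le1/3$, $N=\log(1/\delta)$, $R\ge\delta^{-2}$ and $\varepsilon=\delta R^{-d}$. The constants below depend neither on $\delta$ nor on $R$.

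\smallskip
STEP 1. We find a set on which the density is not small. Let $B=B(x_0,R)$ and $B^c=X\setminus B$. Then
\[ \rho_0\le2\,\one_B\rho_0\one_B+2\,\one_{B^c}\rho_0\one_{B^c}, \]
and the second summand has trace at most $1/4$. Let $n'_t$ be the density of the solution started from $\one_B\rho_0\one_B$. Apply Proposition \ref{decay} with $\alpha=1/R$. For $t\in[R^2,3R^2]$ and a large constant $K\ge2$,
\[
\sum_{|y-x_0|>KR}n'_t(y)\le CR^{-d/2}\Big(\sum_{|y-x_0|>KR}e^{-4d_B(y)/R}\Big)^{1/2}\le\frac18 .
\]
Let $Q$ be the smallest cube containing $B(x_0,KR)$. Then $\sum_Qn_t\ge1/2$, while $\|n_t\|^2\le CR^{-d}$. By the Cauchy--Schwarz inequality, there is $c_1>0$ such that
\begin{equation}\label{fat}
\#\{y\in Q:n_t(y)\ge c_1R^{-d}\}\ge c_1R^d,\qquad R^2\le t\le3R^2 .
\end{equation}

STEP 2. We estimate the dissipation. Let $\vartheta:\R\to[0,1]$ equal $1$ on $[R^2-1,3R^2+1]$, vanish outside $[R^2/2,4R^2]$, and have Lipschitz constant at most $CR^{-2}$. For $z=(j,x)$ set
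\[
\varphi_z=\vartheta(j)\min\big\{1,(dK+1-|x-x_0|/R)^+\big\},\qquad \Psi(t,x)=\sum_j\chi_j(t)\varphi_{(j,x)}^2 .
\]
Let $\mathcal Z$ be the set of $(j,x)$ with $R^2/2\le j\le4R^2$ and $|x-x_0|\le(dK+2)R$. It has at most $CR^{d+2}$ elements. By \eqref{diss} and Proposition \ref{decay},
\begin{equation}\label{Sigma}
\Sigma:=\varepsilon^{-2}\sum_{z\in\mathcal Z}\mathsf e_z^2\le C\varepsilon^{-2}\|\rho_{R^2/4}\|^2\le C\delta^{-2}R^d\le CR^{d+1}.
\end{equation}
By \eqref{crude}, $\sum_{\mathcal Z}\mathsf g_z^2\le\Sigma$. Put $Y=\sum_{\mathcal Z}\varphi_z^2\mathsf g_z^2$. On $[j-1,j+1]\times B(x,3)$ we have $\varphi_{(j,x)}^2\le2\Psi+CR^{-2}$. Therefore
\[ Y\le C\int\sum_x\Psi\,\Gamma\,dt+CR^{-2}\Sigma. \]
Testing \eqref{super} against $\Psi$ gives
\begin{align*}
2\gamma\int\sum_x\Psi\,\Gamma\,dt\le{}&\int\sum_x|\partial_t\Psi|\,\E W(x,x)\,dt\\
&+\Big|\int\sum_{x\sim y}\big(\Psi(t,y)-\Psi(t,x)\big)h_t(y,x)\,\E W(x,y)\,dt\Big| .
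\end{align*}
Here $|\partial_t\Psi|\le CR^{-2}$, and $\E W(x,x)\le N+R^dn(x)$ by Lemma \ref{log}. Since $\sum_xn(x)=1$, the first term is at most $CNR^d$. By Lemma \ref{cell}, the second term is at most
\[
\frac CR\sum_{z\in\mathcal Z}\Big(\varphi_z+\frac1R\Big)\Theta_z\le CR^{d/2}\big(Y^{1/2}+R^{-1}\Sigma^{1/2}\big)+\frac{C\Sigma}R .
\]
In view of \eqref{Sigma}, we have shown that $Y\le CNR^d+CR^{d/2}Y^{1/2}$. Hence $Y\le CNR^d$.

\smallskip
STEP 3. Let $w_t=\log(\varepsilon+n_t)$. We have $\varphi_z=1$ on the cells needed to cover $[R^2,3R^2]\times Q$. By Lemma \ref{cell} and Step 2,
\[
\int_{R^2}^{3R^2}\sum_{\substack{x,y\in Q\\x\sim y}}|w_t(x)-w_t(y)|\,dt\le C\big(R^{d/2+1}Y^{1/2}+\Sigma\big)\le CN^{1/2}R^{d+1}.
\]
The $\ell^1$ Poincar\'e inequality on the cube reads
\[
\sum_{x,y\in Q}|w(x)-w(y)|\le CR^{d+1}\sum_{\substack{x,y\in Q\\x\sim y}}|w(x)-w(y)| .
\]
Let $D_t=\{y\in Q:n_t(y)<\varepsilon\}$. If $\delta$ is small, the values of $w_t$ on $D_t$ and on the set in \eqref{fat} differ by at least $\log(c_1/(2\delta))\ge N/2$. Consequently
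\[
\int_{R^2}^{3R^2}\#D_t\,dt\le CN^{-1/2}R^{d+2}.
\]
Fix $\delta$ so small that the right hand side is at most $R^2V_R/32$, and let $R_0=\delta^{-2}$. The first inequality in \eqref{good} then fails on a set of times of measure at most $R^2/8$.

Finally, $\int_{R^2}^{3R^2}\|\rho_t^\perp\|^2dt\le CR^{-d}$ by \eqref{diss} and Proposition \ref{decay}. With a suitable constant, the second inequality in \eqref{good} also fails on a set of measure at most $R^2/8$. \qed

\section{Appendix}

\subsection{Remarks on the scope of the results}
The papers \cite{KS,Sch,STZ} allow more general translation invariant hopping and more general Markov processes than we do. Within their classes of potentials they prove that the diffusion constant exists as a limit, and they study it as $\lambda\to0$. Corollary \ref{diffusion} settles the positivity and finiteness of the lower and upper diffusion constants for arbitrary potentials. We do not prove that the two coincide for ergodic potentials, and we do not address their behavior for weak noise, which depends on the spectral properties of the Hamiltonian.

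Independence of the noise at different sites enters only through \eqref{gap} and Lemma \ref{moments}. All our estimates concern the mean over the noise. We make no claim of a pointwise lower bound for a single realization.

\end{document}
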